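\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\nn}{\boldsymbol{n}}
\newcommand{\pp}{\boldsymbol{p}}
\newcommand{\qq}{\boldsymbol{q}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\gb}{\mathbf{g}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\title[An instance optimal adaptive least squares method]
{An instance optimal adaptive least squares method for convection dominated diffusion and transport problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{least squares method; adaptivity; instance optimality; convection diffusion problems; transport problems.}
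\subjclass[2020]{65N30, 65N50, 65N15}

\begin{document}

\begin{abstract}
We construct an adaptive first order least squares method with linear elements and prove that it is instance optimal, with constants independent of the diffusion coefficient. Its error, which includes a gradient jump penalty and data oscillation, is bounded by a constant times the smallest error on any bisection mesh with a fixed fraction of its elements. The algorithm is the usual loop with maximum marking. It needs neither coarsening nor a fine initial mesh. The proof uses no ellipticity and applies to every linear first order system with Lipschitz coefficients in dimension $d\ge2$, including pure transport. For convection dominated diffusion we deduce $L^2$ convergence at an algebraic rate, uniformly in the diffusion, on arbitrary Lipschitz polyhedra. For exponential boundary layers, a weighted version attains the uniform rate $N^{-1/(2d-2)}$ with $N$ elements, which is the best possible on shape-regular meshes.
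\end{abstract}

\maketitle

\section{Introduction}
This paper concerns adaptive least squares methods for the problem
\begin{subequations}\label{cd}
\begin{align}
-\epsilon\Delta u+\bb\cdot\nabla u+cu&=f\quad\text{in }\Omega,\\
u&=g\quad\text{on }\partial\Omega,
\end{align}
\end{subequations}
on a bounded Lipschitz polyhedron $\Omega\subset\mathbb R^d$, $d\ge2$. We take $0<\epsilon\le1$, $f\in H^1(\Omega)$ and $g\in H^{1/2}(\partial\Omega)$. The coefficients $\bb$ and $c$ are Lipschitz. As in \cite{AM,CFLQ}, we suppose that there is $\psi\in W^{1,\infty}(\Omega)$ with
\begin{equation}\label{flow}
\bb\cdot\nabla\psi\ge b_0>0,\qquad c-\tfrac12\nabla\cdot\bb\ge0\qquad\text{in }\Omega .
\end{equation}

Chen, Fu, Li and Qiu \cite{CFLQ} showed that a first order least squares method for \eqref{cd} can be $L^2$ stable uniformly in $\epsilon$. They also observed that a weak outflow condition gives good accuracy on coarse meshes. Their error bounds contain Sobolev norms of $u$, which blow up when layers form. Since a least squares functional is a computable error bound, it is natural to treat the layers by adaptive refinement, as in \cite{CCY}. The question is whether an adaptive loop finds nearly the best meshes, uniformly in $\epsilon$.

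For elliptic problems, optimality of adaptive methods is well understood. Optimal rates are proved in \cite{BDD,St07,CFPP}, and for maximum marking in \cite{Li}. Diening, Kreuzer and Stevenson \cite{DKS} proved the stronger property of instance optimality for the planar Poisson problem, and a recent result for the heat equation is \cite{FGN}. For least squares methods we refer to \cite{CP,FP} and the review \cite{Br}. Dahmen \cite{Da} has recently studied conditions under which bulk marking gives linear convergence and optimal rates for well-posed first order formulations, including space-time formulations of the heat and wave equations.

Much less is known when convection dominates. Robust estimators exist \cite{Ve}, but Cohen, Dahmen and Welper \cite{CDW} found that error reduction can be delayed until the layers are resolved. Erath and Praetorius \cite{EP} proved optimal rates for the streamline diffusion method. Their result is asymptotic, and its constants depend on P\'eclet numbers. For pure transport, Dahmen and Stevenson \cite{DS} proved error reduction in one dimension and obtained partial results in higher dimensions. An $\epsilon$-uniform analysis of an adaptive algorithm is available in one dimension \cite{KS}, and the multidimensional case is among the open problems discussed in \cite{RS}. The obstacle for the elliptic theory is that the estimator is not localized: the residual caused by one coarse element can be spread along a whole streamline.

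We add a penalty to the least squares functional and use the local contributions of this penalty for marking. Let $E(\T)^2$ be the minimum of the penalized functional on a mesh $\T$. Let $\T_\ell$ be the adaptive meshes, $N_\ell=\#\T_\ell$, and let $u_\ell$ be the approximations of $u$. Our main result is
\begin{equation}\label{intro}
\|u-u_\ell\|_{L^2(\Omega)}\le CE(\T_\ell),\qquad
E(\T_\ell)\le C\min_{\#\T\le N_\ell/C}E(\T),
\end{equation}
where $C$ is independent of $\epsilon$, $f$, $g$ and $\ell$. The second inequality holds for all linear first order systems and assumes only upper bounds on the coefficients. We know of no earlier optimality theorem for an adaptive refinement loop in several dimensions that is uniform in the convection dominated limit or covers pure transport.

We derive two consequences for \eqref{cd}. For smooth data, $\|u-u_\ell\|_{L^2(\Omega)}\le CN_\ell^{-\gamma}$ uniformly in $\epsilon$, with a small $\gamma>0$ and no assumption on the layers. Under the usual derivative bounds for exponential layers, a weighted functional gives $\gamma=1/(2d-2)$, and this exponent is sharp.

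The proof treats the adaptive loop as a greedy algorithm. The key inequality is modeled on the analysis of greedy algorithms for general dictionaries in \cite{DT,BCDD}, and refinement acts like the monotone reweighting in \cite{EV}. The use of a monotone energy that contains the oscillation follows \cite{DKS}. The penalty on gradient jumps is that of the continuous interior penalty method \cite{BH}, and the role of the critical Sobolev exponent in adaptive approximation is classical \cite{BDDP}. Our results are limited to linear elements and shape-regular meshes. As in \cite{DKS}, optimality refers to the number of elements, and we make no claim of optimal total work.

Section 2 describes the method and states the theorems. Section 3 reduces instance optimality to three lemmas, which are proved in Section 4. Section 5 contains the estimates specific to \eqref{cd}, and Section 6 treats transport reaction problems.

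\section{Adaptive least squares method and main theoretical results}

\subsection{Setting of meshes}
Let $\T_0$ be a conforming simplicial mesh of $\Omega$ that satisfies the matching condition of \cite[Section 4]{St08}. Let $\mathbb T$ be the set of its conforming refinements by newest vertex bisection. These meshes are uniformly shape-regular, and they include all uniform refinements of $\T_0$. Two elements of meshes in $\mathbb T$ are nested or have disjoint interiors. If $\T_{j+1}$ is the coarsest conforming refinement of $\T_j$ in which all elements of $\M_j\subset\T_j$ are bisected, then by \cite{BDD,St08}
\begin{equation}\label{closure}
\#\T_\ell-\#\T_0\le C\sum_{j<\ell}\#\M_j .
\end{equation}

We put $h_K=|K|^{1/d}$ and $h_\T|_K=h_K$. The jump across an interior face is $[\,\cdot\,]$. The $L^2$ norm on a set $G$ is $\|\cdot\|_G$, and we omit $G$ when $G=\Omega$. The inner products on $\Omega$ and $\partial\Omega$ are $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$.

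\subsection{First order least squares functionals}
We consider a system
\begin{equation}\label{system}
\LL U:=\sum_{i=1}^dA_i\partial_iU+BU=\ff\ \text{ in }\Omega,\qquad B_\partial U=\gb\ \text{ on }\partial\Omega,
\end{equation}
whose matrices need not be square. The unknown lies in the space $\U$ of functions in $H^1(\Omega;\mathbb R^m)$ whose components vanish on prescribed, possibly empty, unions of boundary faces of $\T_0$. The datum $\ff$ is in $H^1$ on each element of $\T_0$, and $\gb\in L^2(\partial\Omega)$. We assume that, for a weight $\rho>0$ on $\overline\Omega$ and a constant $\Lambda$,
\begin{subequations}\label{coef}
\begin{align}
&\|\rho\|_{W^{1,\infty}(\Omega)}+\sum_i\|A_i\|_{W^{1,\infty}(\Omega)}+\|B\|_{W^{1,\infty}(\Omega)}\le\Lambda,\\
&\dist(\cdot,\partial\Omega)+\sum_i|A_i|\le\Lambda\rho\ \text{ in }\Omega,\qquad |B_\partial|\le\Lambda\rho\ \text{ on }\partial\Omega .
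\end{align}
\end{subequations}
For $\rho=1$ this says only that $A_i$ and $B$ are Lipschitz and $B_\partial$ is bounded. The residuals and the least squares error of $V\in\U$ are
\[
r(V)=\LL V-\ff,\qquad r_\partial(V)=B_\partial V-\gb,\qquad
R(V)^2=\|r(V)\|^2+\|r_\partial(V)\|_{\partial\Omega}^2 .
\]

For problem \eqref{cd} we set $\kappa=(\epsilon\rho)^{1/2}$ and $\qq=-\kappa\nabla u$. Then $\LL(\qq,u)=\ff:=(0,\rho f)$, where
\begin{equation}\label{cdsystem}
\LL(\pp,w)=\Big(\pp+\kappa\nabla w,\ \ \kappa\nabla\cdot\pp+\big(\rho\bb+\tfrac\epsilon2\nabla\rho\big)\cdot\nabla w+\rho cw\Big).
\end{equation}
We use two versions of this system.

\smallskip
\noindent\emph{The weak version.} Take $\rho=1$, which gives the system of \cite{CFLQ}, and $\U=H^1(\Omega;\mathbb R^{d+1})$. Let $\Gamma^-=\{x\in\partial\Omega:\bb\cdot\nn<0\}$ and $\chi=\min\{1,\dist(\cdot,\Gamma^-)\}$, so that $\chi\bb\cdot\nn\ge0$ on $\partial\Omega$. The boundary residual is
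\begin{equation}\label{omega}
r_\partial(\pp,w)=\omega^{1/2}(w-g),\qquad \omega=\frac{\epsilon}{\epsilon+\chi\,\bb\cdot\nn}.
\end{equation}
Like the weight in \cite{CFLQ}, $\omega$ is small on the outflow boundary. Unlike that weight, it does not grow under refinement.

\smallskip
\noindent\emph{The weighted version.} Assume $g=0$, and take $B_\partial=0$, $\gb=0$ and $\U=H^1(\Omega;\mathbb R^d)\times H^1_0(\Omega)$. Let $\rho\in W^{2,\infty}(\Omega)$ satisfy, uniformly in $\epsilon$,
\begin{equation}\label{rho}
\begin{gathered}
\epsilon+\dist(\cdot,\partial\Omega)\le C\rho,\qquad \bb\cdot\nabla\rho\le-b_1<0,\\
\|\rho\|_{W^{1,\infty}(\Omega)}+\epsilon\|D^2\rho\|_{L^\infty(\Omega)}\le C.
\end{gathered}
\end{equation}
One should think of $\rho$ as $\epsilon$ plus the distance to the outflow boundary. Other weighted residual norms are used in \cite{CW,DH}.

\smallskip
In both versions $\kappa\le C\rho$ and $|\nabla\kappa|\le C$. Hence \eqref{coef} holds with $\Lambda$ independent of $\epsilon$.

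\subsection{The adaptive method}
Let $\U_\T\subset\U$ consist of the continuous piecewise affine functions on $\T\in\mathbb T$. For $V\in\U_\T$ and $K\in\T$ define
\begin{align*}
S_K(V)^2&=h_K\|\rho[\nabla V]\|^2_{\partial K\cap\Omega}+h_K^2\|V\|^2_{H^1(K)},\\
\osc_K^2&=h_K\|[\ff]\|^2_{\partial K\cap\Omega}+h_K^2\|\nabla\ff\|_K^2 .
\end{align*}
Their sums over $\T$ are $S_\T(V)^2$ and $\osc(\T)^2$. With the function $\theta_K=\min\{h_K/\rho,(h_K/\rho)^{1/4}\}$ on $K$, the local penalty is
\begin{equation}\label{eta}
\begin{split}
\eta_K(V)^2={}&S_K(V)^2+\osc_K^2+\|\theta_Kr(V)\|_K^2\\
&+h_K\|r(V)\|^2_{\partial K\cap\partial\Omega}+h_K\|r_\partial(V)\|^2_{\partial K\cap\partial\Omega}.
\end{split}
\end{equation}
The discrete solution $U_\T$ is the minimizer over $\U_\T$ of
\begin{equation}\label{J}
J_\T(V)=R(V)^2+\sum_{K\in\T}\eta_K(V)^2,\qquad\text{and we put}\quad E(\T)=J_\T(U_\T)^{1/2}.
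\end{equation}
It solves a sparse, symmetric and positive definite linear system. There is no penalty parameter to tune.

Fix $0<\mu\le1$. For $\ell=0,1,2,\dots$ the algorithm performs three steps.
\begin{enumerate}
\item Compute $U_\ell=U_{\T_\ell}$ and $t_\ell=\max_{K\in\T_\ell}\eta_K(U_\ell)^2$.
\item Choose a nonempty set $\M_\ell\subset\{K\in\T_\ell:\eta_K(U_\ell)^2\ge\mu t_\ell\}$.
\item Bisect the elements of $\M_\ell$ and restore conformity, to obtain $\T_{\ell+1}$.
\end{enumerate}
Taking the whole set in step (2) is the standard maximum strategy. We write $N_\ell=\#\T_\ell$ and, for \eqref{cdsystem}, $U_\ell=(\qq_\ell,u_\ell)$.

\begin{remark}
Lemmas \ref{local} and \ref{interp} show that $J_\T(V)^{1/2}$ is equivalent to $R(V)+S_\T(V)+\osc(\T)$, and that for all $W\in\U\cap H^2(\Omega;\mathbb R^m)$,
\[
E(\T)\le C\Big(R(W)+\big\|h_\T(\rho|D^2W|+|\nabla W|+|W|)\big\|+\osc(\T)\Big).
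\]
Thus the penalty has the size of the usual interpolation bound.
\end{remark}

\subsection{Main theoretical results}
The first theorem does not require \eqref{system} to be elliptic, or even well posed.

\begin{theorem}\label{T1}
Assume \eqref{coef}. There are constants $C_1$ and $C$, depending only on $\T_0$, $\Lambda$, $\mu$ and the size of the system, such that
\[
E(\T_\ell)\le CE(\T_*)\qquad\text{for all }\T_*\in\mathbb T\text{ and all }\ell\text{ with }N_\ell\ge C_1\#\T_* .
\]
In particular, for both versions of \eqref{cdsystem} the constants are independent of $\epsilon$, $f$ and $g$.
\end{theorem}

In the next three theorems we assume \eqref{flow}, and $C$ is independent of $\epsilon$ and $\ell$.

\begin{theorem}\label{T2}
For both versions, $\|u-w\|\le CR(\pp,w)$ for all $(\pp,w)\in\U$, with $C$ independent of $f$ and $g$. Hence $\|u-u_\ell\|\le CE(\T_\ell)$. In the weighted version, $\|\kappa\nabla(u-w)\|+\|\qq-\pp\|\le CR(\pp,w)$ as well.
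\end{theorem}

\begin{theorem}\label{T3}
Let $f\in W^{1,\infty}(\Omega)$, and let $g$ be the trace of a function in $W^{2,\infty}(\Omega)$. There is $\gamma>0$, depending only on $d$, such that the weak version satisfies
\[
\|u-u_\ell\|+E(\T_\ell)\le CN_\ell^{-\gamma}\qquad\text{for all }\ell\ge0,\ 0<\epsilon\le1 .
\]
\end{theorem}

The proof gives $\gamma=1/(108d)$, which we have not tried to optimize. The theorem allows characteristic layers, interior layers and reentrant corners. By Theorem \ref{T1}, the algorithm attains a better rate for $E$ whenever some sequence of meshes does.

For the last theorem, let $\Omega=(0,1)^d$ and suppose that all components of $\bb$ are at least $b>0$. Put
\begin{equation}\label{cube}
\rho(x)=\Big(\sum_{i=1}^d\frac1{\epsilon+1-x_i}\Big)^{-1},\qquad d_+(x)=\min_i(1-x_i).
\end{equation}

\begin{theorem}\label{T4}
The weight \eqref{cube} satisfies \eqref{rho}. Suppose that, with $a,C_0>0$ independent of $\epsilon$,
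\begin{equation}\label{layer}
\|\nabla(\rho f)\|\le C_0,\qquad |D^ju|\le C_0\big(1+\epsilon^{-j}e^{-ad_+/\epsilon}\big)\quad(0\le j\le3).
\end{equation}
Then the weighted version satisfies
\begin{equation}\label{sharp}
\|u-u_\ell\|+E(\T_\ell)\le CN_\ell^{-1/(2d-2)}\qquad\text{for all }\ell\ge0,\ 0<\epsilon\le1 .
\end{equation}
The exponent is optimal: there is a family of problems satisfying \eqref{layer} such that, for each $N$, some member has
\[
\|u-v\|\ge c_0N^{-1/(2d-2)}
\]
for every, possibly discontinuous, piecewise polynomial $v$ of degree $k$ on every shape-regular mesh with at most $N$ elements. Here $c_0>0$ depends only on $d$, $k$ and the shape regularity.
\end{theorem}

Hypothesis \eqref{layer} is the usual description of exponential layers, see \cite[Part III]{RST}. It requires compatibility of the data at the corners, and it is used only in Theorem \ref{T4}.

\section{The approach to analysis}
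In this section and the next we assume only \eqref{coef}, and constants depend on the quantities listed in Theorem \ref{T1}. We compare both the adaptive error and the best error with a quantity that involves no mesh. Let
\[
\tau=\frac{2d}{d+2}\in[1,2),\qquad\text{so that}\quad\frac1\tau=\frac12+\frac1d\quad\text{and}\quad W^{1,\tau}(\Omega)\subset L^2(\Omega).
\]
A \emph{comparison pair} consists of $W\in\U$ and a matrix field $Y\in W^{1,\tau}(\Omega;\mathbb R^{m\times d})$. For such a pair put
\[
\alpha=R(W)+\|\rho\nabla W-Y\|,\qquad \nu=\|\nabla Y\|_{L^\tau(\Omega)}+\|W\|_{W^{1,\tau}(\Omega)} .
\]
We define the $K$-functional
\begin{equation}\label{K}
\KK(s)=\inf_{(W,Y)}(\alpha+s\nu),\qquad s>0 .
\end{equation}
It is nondecreasing, and $\KK(\lambda s)\le\lambda\KK(s)$ for $\lambda\ge1$. For smooth $W$ one can take $Y=\rho\nabla W$.

The analysis rests on three lemmas. The first says that every marked element lowers the minimum by a definite amount.

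\begin{lemma}\label{gain}
For all $\ell$, we have $t_\ell\,\#\M_\ell\le C\big(E(\T_\ell)^2-E(\T_{\ell+1})^2\big)$.
\end{lemma}

The second bounds the error by the \emph{largest} indicator, with a constant that does not depend on the number of elements. It replaces discrete reliability.

\begin{lemma}\label{key}
Let $\T\in\mathbb T$ and $t=\max_{K\in\T}\eta_K(U_\T)^2$. For every comparison pair,
\[
E(\T)^2\le C\big(\alpha^2+\nu^\tau t^{1-\tau/2}+\osc(\T)^2\big).
\]
\end{lemma}

The third says that no mesh does better than the $K$-functional.

\begin{lemma}\label{inverse}
If $\T\in\mathbb T$ has $N$ elements, then $\KK(N^{-1/d})\le CE(\T)$.
\end{lemma}

Since $\osc(\T_*)\le E(\T_*)$, Theorem \ref{T1} follows from Lemma \ref{inverse} and the next result.

\begin{theorem}\label{TK}
There are $C_1$ and $C$ such that, for $\T_*\in\mathbb T$ with $N$ elements,
\begin{equation}\label{direct}
E(\T_\ell)\le C\big(\KK(N^{-1/d})+\osc(\T_*)\big)\qquad\text{whenever }N_\ell\ge C_1N .
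\end{equation}
If $\ff\in H^1(\Omega)$, then for all $\ell\ge0$,
\begin{equation}\label{rate}
E(\T_\ell)\le C\big(\KK(N_\ell^{-1/d})+N_\ell^{-1/d}\|\nabla\ff\|\big).
\end{equation}
\end{theorem}

\begin{proof}
Take any $D>\KK(N^{-1/d})+\osc(\T_*)$ and a pair with $\alpha+N^{-1/d}\nu\le D$. For $i\ge0$ let $\lambda_i=2^iD^2/N$, and let $\ell_i$ be the first index with $t_{\ell_i}\le\lambda_i$. This index exists because $\sum_\ell t_\ell<\infty$ by Lemma \ref{gain}. We have $\ell_0\ge\ell_1\ge\cdots$, and $\ell_i=0$ for large $i$.

Let $\mathcal A$ be the set of simplices that are bisected on the way from $\T_0$ to $\T_*$, so that $\#\mathcal A\le N$. An element of $\T_{\ell_i}$ either belongs to $\mathcal A$ or lies in an element of $\T_*$. The number $\osc_K$ depends only on $K$, and $\osc_K^2\le\lambda_i$ for $K\in\T_{\ell_i}$. Therefore
\[
\osc(\T_{\ell_i})^2\le\osc(\T_*)^2+\sum_{K\in\mathcal A,\ \osc_K^2\le\lambda_i}\osc_K^2 .
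\]
Moreover $D^2/\lambda_i=2^{-i}N$ and
\[
\nu^\tau\lambda_i^{-\tau/2}\le\big(2^{-i}N^{1+2/d}\big)^{\tau/2}=2^{-i\tau/2}N .
\]
We apply Lemma \ref{key} on $\T_{\ell_i}$, divide by $\lambda_i$ and sum over $i$. This gives
\begin{equation}\label{sum}
\sum_{i\ge0}\frac{E(\T_{\ell_i})^2}{\lambda_i}\le CN+C\sum_{K\in\mathcal A}\ \sum_{i:\ \lambda_i\ge\osc_K^2}\frac{\osc_K^2}{\lambda_i}\le CN,
\end{equation}
because each inner sum is at most $2$. The term $i=0$ shows that $E(\T_{\ell_0})\le CD$.

For $\ell_{i+1}\le\ell<\ell_i$ we have $t_\ell>\lambda_i=\lambda_{i+1}/2$. Summing Lemma \ref{gain} over each of these ranges and using \eqref{sum}, we get
\[
\sum_{\ell<\ell_0}\#\M_\ell\le C\sum_{i\ge0}\frac{E(\T_{\ell_{i+1}})^2}{\lambda_{i+1}}\le CN .
\]
By \eqref{closure}, $N_{\ell_0}<C_1N$ for a constant $C_1$ independent of $D$. If $N_\ell\ge C_1N$, then $\ell>\ell_0$, and so $E(\T_\ell)\le E(\T_{\ell_0})\le CD$. The infimum over $D$ gives \eqref{direct}.

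Now let $\ff\in H^1(\Omega)$. If $N_\ell\ge C_1N_0$, let $\T_*$ be the finest uniform refinement with $C_1\#\T_*\le N_\ell$. Then $\#\T_*>N_\ell/(2C_1)$ and $\osc(\T_*)\le CN_\ell^{-1/d}\|\nabla\ff\|$, so \eqref{direct} gives \eqref{rate}. If $N_\ell<C_1N_0$, we use Lemma \ref{key} on $\T_0$. Since $t_0\le E(\T_0)^2$, Young's inequality gives $E(\T_\ell)\le E(\T_0)\le C(\KK(1)+\osc(\T_0))$, which again implies \eqref{rate}.
\end{proof}

\begin{remark}
In the plane, the method attains the rates of the classical approximation classes. Let $d=2$, $\ff\in H^1(\Omega)$ and $R(U)=0$. Suppose that $\|U-V_j\|_{H^1(\Omega)}\le C2^{-j\gamma}$ with $0<\gamma<1/2$, where $V_j$ is a finite element function on a mesh in $\mathbb T$ with at most $C2^j$ elements. The common refinement of two consecutive meshes also has at most $C2^j$ elements. On it, the trace and Cauchy--Schwarz inequalities bound the total variation of $\rho\nabla(V_j-V_{j-1})$ by $C2^{j(1/2-\gamma)}$. By summation the same bound holds for $\rho\nabla V_j$. Taking $W=V_j$ and smooth approximations $Y$ of $\rho\nabla V_j$ gives $\KK(2^{-j/2})\le C2^{-j\gamma}$. Hence $E(\T_\ell)=O(N_\ell^{-\gamma})$.
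\end{remark}

\section{Proof of instance optimality}
It remains to prove Lemmas \ref{gain}, \ref{key} and \ref{inverse}. Put $\rho_K=\max_K\rho$. Every element contains a point at distance at least $h_K/C$ from $\partial\Omega$, so \eqref{coef} gives
\begin{equation}\label{hrho}
h_K\le C\rho_K .
\end{equation}
Let $\widetilde K$ be the union of the elements that touch an element touching $K$. These patches have bounded overlap, and $|\rho-\rho_K|\le Ch_K$ on $\widetilde K$. Since $\Omega$ is Lipschitz, the elements around a vertex are connected through faces. Hence the Sobolev--Poincar\'e inequality holds on $\widetilde K$ with a uniform constant. We also use
\begin{equation}\label{holder}
\|\phi\|_{L^\tau(K)}\le h_K\|\phi\|_K,
\end{equation}
and the reverse inequality, up to a constant, for affine $\phi$.

\subsection{Properties of the penalty}

\begin{proof}[Proof of Lemma \ref{gain}]
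Regard $U_\ell$ as an element of $\U_{\T_{\ell+1}}$. Neither $\nabla U_\ell$ nor $\ff$ jumps across a new face inside an old element. If $K'\subsetneq K$, then $h_{K'}\le2^{-1/d}h_K$. Thus each of the weights $h_K$, $h_K^2$, $\theta_K^2$ in \eqref{eta} is multiplied, pointwise, by at most $2^{-1/(2d)}$ when $K$ is refined. Consequently
\[
E(\T_{\ell+1})^2\le J_{\T_{\ell+1}}(U_\ell)\le E(\T_\ell)^2-\big(1-2^{-1/(2d)}\big)\,\mu t_\ell\,\#\M_\ell .\qedhere
\]
\end{proof}

We write $R_K(V)^2=\|r(V)\|_K^2+\|r_\partial(V)\|^2_{\partial K\cap\partial\Omega}$.

\begin{lemma}\label{local}
For $V\in\U_\T$ and $K\in\T$,
\begin{align}
h_K\|\nabla r(V)\|_K+h_K^{1/2}\|[r(V)]\|_{\partial K\cap\Omega}&\le C\big(S_K(V)+\osc_K\big),\label{l1}\\
(h_K/\rho_K)\|r(V)\|_K&\le C\eta_K(V),\label{l2}\\
\eta_K(V)&\le C\big(R_K(V)+S_K(V)+\osc_K\big).\label{l3}
\end{align}
\end{lemma}

\begin{proof}
Since $V$ is piecewise affine, $|\nabla\LL V|\le C(|\nabla V|+|V|)$ in $K$. Also $|[\LL V]|\le C\rho|[\nabla V]|$ on interior faces. This proves \eqref{l1}. By \eqref{hrho} we have $h_K/\rho_K\le C\theta_K$, which proves \eqref{l2}.

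Let $d_K=\dist(\cdot,\partial K)$. On $K$ we have $d_K\le\Lambda\rho$, so $\theta_K^2\le C(h_K/d_K)^{1/2}$. For $y$ at most half the inradius, $\{d_K=y\}$ is the boundary of a simplex similar to $K$ and of comparable size. The trace inequality on that simplex gives, for $\phi\in H^1(K)$,
\[
h_K\|\phi\|^2_{\{d_K=y\}}\le C\big(\|\phi\|_K^2+h_K^2\|\nabla\phi\|_K^2\big).
\]
Multiply by $(h_Ky)^{-1/2}$ and integrate over these $y$. Since $\theta_K\le C$ on the rest of $K$, we obtain
\[
\|\theta_K\phi\|_K^2+h_K\|\phi\|_{\partial K}^2\le C\big(\|\phi\|_K^2+h_K^2\|\nabla\phi\|_K^2\big).
\]
With $\phi=r(V)$ and \eqref{l1}, this proves \eqref{l3}.
\end{proof}

\subsection{Interpolation}
Let $I$ be the Scott--Zhang operator \cite{SZ}, applied to each component and chosen so that $I\U\subset\U_\T$. It reproduces affine functions. If $K'$ is $K$ or a neighbor of $K$, then
\begin{equation}\label{SZ}
\|\nabla I\phi\|_{L^\tau(K')}+h_K^{-1}\|\phi-I\phi\|_{L^\tau(K')}\le C\|\nabla\phi\|_{L^\tau(\widetilde K)} .
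\end{equation}
This includes the case $\tau=1$. For a comparison pair put $a_K=\alpha_K+\nu_K$, where
\[
\alpha_K=\|\rho\nabla W-Y\|_{\widetilde K},\qquad
\nu_K=\|\nabla Y\|_{L^\tau(\widetilde K)}+\|W\|_{W^{1,\tau}(\widetilde K)} .
\]

\begin{lemma}\label{interp}
The error $e=W-IW$ satisfies
\begin{equation}\label{i1}
\|\rho\nabla e\|_K+\frac{\rho_K}{h_K}\|e\|_K+h_K^{-1/2}\|\rho e\|_{\partial K}+S_K(IW)\le Ca_K .
\end{equation}
Moreover,
\begin{equation}\label{i2}
R_K(IW)+\eta_K(IW)\le C\big(R_K(W)+a_K+\osc_K\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\overline Y$ be the mean of $Y$ over $\widetilde K$. The Sobolev--Poincar\'e inequality gives $\|\rho\nabla W-\overline Y\|_{\widetilde K}\le Ca_K$. Choose an affine function $\pi$ with $\rho_K\nabla\pi=\overline Y$. Then
\[
\rho_K\nabla(W-\pi)=(\rho\nabla W-\overline Y)+(\rho_K-\rho)\nabla W,
\]
and \eqref{holder} yields
\begin{equation}\label{i3}
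\rho_K\|\nabla(W-\pi)\|_{L^\tau(\widetilde K)}\le Ch_Ka_K .
\end{equation}
We apply \eqref{SZ} to $\phi=W-\pi$. With the scaled Sobolev inequality for $e$ and the reverse of \eqref{holder} for $\nabla(IW-\pi)$, we get
\begin{align}
\rho_K\|e\|_K&\le C\rho_K\big(\|\nabla e\|_{L^\tau(K)}+h_K^{-1}\|e\|_{L^\tau(K)}\big)\le Ch_Ka_K,\label{i4}\\
\rho_K\|\nabla(IW-\pi)\|_{K'}&\le Ca_K\quad\text{for $K'=K$ and its neighbors.}\label{i5}
\end{align}
Since $[\nabla\pi]=0$, \eqref{i5} bounds the jump part of $S_K(IW)$. For the other part,
\[
h_K\|IW\|_{H^1(K)}\le C\|IW\|_{W^{1,\tau}(K)}\le C\nu_K .
\]
Next, \eqref{i3} and \eqref{hrho} give $h_K\|\nabla\pi\|_K=\|\nabla\pi\|_{L^\tau(K)}\le Ca_K$. Hence
\[
\|\rho\nabla(W-\pi)\|_K\le\|\rho\nabla W-\overline Y\|_K+Ch_K\|\nabla\pi\|_K\le Ca_K .
\]
Together with \eqref{i5} this gives $\|\rho\nabla e\|_K\le Ca_K$. By \eqref{i4} and \eqref{hrho}, $\|e\|_K\le Ca_K$. Thus $h_K^{-1}\|\rho e\|_K+\|\nabla(\rho e)\|_K\le Ca_K$, and the trace inequality for $\rho e$ completes \eqref{i1}.

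Finally, $|\LL e|\le C(\rho|\nabla e|+|e|)$ and $|B_\partial e|\le C\rho|e|$. So $R_K(IW)\le R_K(W)+Ca_K$, and \eqref{i2} follows from \eqref{l3}.
\end{proof}

\subsection{Comparison with the $K$-functional}

\begin{proof}[Proof of Lemma \ref{key}]
Write $E=E(\T)$, and let $r$, $r_\partial$, $\eta_K$ be evaluated at $U_\T$. The functional $J_\T$ has the form $\|\Phi(V)\|^2$ for an affine map $\Phi$ into a Hilbert space. At the minimizer, $\Phi(U_\T)$ is orthogonal to $\Phi(IW)-\Phi(U_\T)$. We apply the Cauchy--Schwarz inequality to the penalty components on each element and obtain
\begin{equation}\label{k1}
\begin{split}
E^2&\le(r,r(IW))+\langle r_\partial,r_\partial(IW)\rangle+\sum_K\eta_K\,\eta_K(IW)\\
&\le E\,R(W)+|(r,\LL e)|+|\langle r_\partial,B_\partial e\rangle|+\sum_K\eta_K\,\eta_K(IW),
\end{split}
\end{equation}
where $e=W-IW$. Integrate $(r,\LL e)$ by parts on each element. The matrices $A_i$ and the function $e$ have no jumps, so by \eqref{coef},
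\begin{align*}
&|(r,\LL e)|+|\langle r_\partial,B_\partial e\rangle|
\le C\sum_K\big(\rho_K\|\nabla r\|_K+\|r\|_K\big)\|e\|_K\\
&\qquad+C\sum_K\big(\|[r]\|_{\partial K\cap\Omega}+\|r\|_{\partial K\cap\partial\Omega}+\|r_\partial\|_{\partial K\cap\partial\Omega}\big)\|\rho e\|_{\partial K}.
\end{align*}
By \eqref{i1}, \eqref{l1}, \eqref{l2} and \eqref{eta}, the right side is at most $C\sum_K\eta_Ka_K$. We insert this and \eqref{i2} into \eqref{k1}. Since $\sum_K\eta_K^2\le E^2$ and $\sum_K\alpha_K^2\le C\alpha^2$,
\[
E^2\le CE\big(\alpha+\osc(\T)\big)+C\sum_K\eta_K\nu_K .
\]
We also have $\sum_K\nu_K^\tau\le C\nu^\tau$. The exponent conjugate to $\tau$ satisfies $1/\tau'=1/2-1/d$, with $\tau'=\infty$ for $d=2$. By H\"older's inequality and interpolation between $\ell^2$ and $\ell^\infty$,
\[
\sum_K\eta_K\nu_K\le C\nu\,\|(\eta_K)\|_{\ell^{\tau'}}\le C\nu\,t^{1/d}E^{1-2/d}.
\]
Young's inequality now gives $E^2\le C\big(\alpha^2+\osc(\T)^2+(\nu t^{1/d})^\tau\big)$. This is the claim, because $\tau/d=1-\tau/2$.
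\end{proof}

\begin{proof}[Proof of Lemma \ref{inverse}]
Take $W=U_\T$. For each vertex $z$ choose an element $K_z\ni z$. Let $Y$ be the continuous piecewise affine field with $Y(z)=\rho(z)\nabla W|_{K_z}$. For a vertex $z$ of $K$, connect $K$ to $K_z$ through interior faces $F\ni z$. Then
\[
\big|Y(z)-\rho_K\nabla W|_K\big|\le\rho(z)\sum_{F\ni z}\big|[\nabla W]|_F\big|+Ch_K\big|\nabla W|_K\big| .
\]
Since $\rho(z)\le\min_F\rho+Ch_K$, the right side is at most $Ch_K^{-d/2}\sum_{K'\subset\widetilde K}S_{K'}(W)$. It follows that
\[
\|Y-\rho\nabla W\|+\|h_\T\nabla Y\|\le CS_\T(W).
\]
By H\"older's inequality, every $\phi\in L^2(\Omega)$ satisfies
\[
\|\phi\|_{L^\tau(\Omega)}\le\|h_\T^{-1}\|_{L^d(\Omega)}\|h_\T\phi\|=N^{1/d}\|h_\T\phi\| .
\]
Applying this to $\nabla Y$, $\nabla W$ and $W$ gives $N^{-1/d}\nu\le CS_\T(W)$. Hence $\alpha+N^{-1/d}\nu\le CE(\T)$.
\end{proof}

This completes the proof of Theorem \ref{T1}.

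\begin{remark}
The last proof works on any conforming shape-regular mesh. By \eqref{rate}, if $\ff\in H^1(\Omega)$, the adaptive meshes therefore compete with all such meshes, up to the term $N_\ell^{-1/d}\|\nabla\ff\|$. The restriction to linear elements comes from the condition $\tau\ge1$. For degree $k$ the corresponding exponent is $2d/(d+2k)$.
\end{remark}

\section{Convergence analysis for convection dominated diffusion}
We now assume \eqref{flow}. Constants may depend on $\bb$, $c$ and $\psi$, but not on $\epsilon$.

\subsection{Stability}
Put $a(v,z)=\epsilon(\nabla v,\nabla z)+(\bb\cdot\nabla v+cv,z)$. We use weighted test functions as in \cite{AM,CFLQ}. Let $v\in H^1_0(\Omega)$ and $b'>0$. Let $\zeta$ be Lipschitz, with $\zeta\ge2\epsilon|\nabla\zeta|^2/b'$ and $\bb\cdot\nabla\zeta\le-b'$. Integration by parts, \eqref{flow} and Young's inequality give
\begin{equation}\label{energy}
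\begin{split}
a(v,\zeta v)&\ge\epsilon\|\zeta^{1/2}\nabla v\|^2+\epsilon(\nabla v,v\nabla\zeta)-\tfrac12(v\,\bb\cdot\nabla\zeta,v)\\
&\ge\tfrac\epsilon2\|\zeta^{1/2}\nabla v\|^2+\tfrac{b'}4\|v\|^2 .
\end{split}
\end{equation}
If instead $\bb\cdot\nabla\zeta\ge b'$, the final lower bound holds for $a(\zeta v,v)$.

We also need the Rellich identity. If $z\in H^1_0(\Omega)$ and $\Delta z\in L^2(\Omega)$, then $\partial_nz\in L^2(\partial\Omega)$ by \cite[Chapter 5]{Ne}. For every Lipschitz vector field $\boldsymbol X$,
\begin{equation}\label{rellich}
\begin{split}
\int_{\partial\Omega}\boldsymbol X\cdot\nn\,|\partial_nz|^2={}&2(\Delta z,\boldsymbol X\cdot\nabla z)\\
&+\int_\Omega\big(2\nabla z\cdot(\nabla\boldsymbol X)\nabla z-(\nabla\cdot\boldsymbol X)|\nabla z|^2\big).
\end{split}
\end{equation}
On a Lipschitz domain this follows from the identity for smooth functions and the density theorem of \cite{CD}.

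\begin{proof}[Proof of Theorem \ref{T2}]
Let $e=w-u$ and $(\boldsymbol r_1,r_2)=r(\pp,w)=\LL(\pp-\qq,e)$. Note that $\pp-\qq\in H(\operatorname{div},\Omega)$. Test $r_2$ with $z\in H_0^1(\Omega)$, integrate the divergence by parts, and substitute $\pp-\qq=\boldsymbol r_1-\kappa\nabla e$. Since $\kappa\nabla\kappa=\frac\epsilon2\nabla\rho$, we find
\begin{equation}\label{erroreq}
a(e,\rho z)=(r_2,z)+(\boldsymbol r_1,\nabla(\kappa z)).
\end{equation}

In the weighted version $e\in H_0^1(\Omega)$. Take $\zeta=\rho+M\epsilon$ with a fixed $M$ so large that \eqref{energy} applies, and let $z=\zeta e/\rho$. As $\epsilon\le C\rho$, both $\zeta/\rho$ and $\nabla(\kappa\zeta/\rho)$ are bounded. Hence \eqref{energy} and \eqref{erroreq} give
\[
\|e\|^2+\|\kappa\nabla e\|^2\le CR(\pp,w)\big(\|e\|+\|\kappa\nabla e\|\big).
\]
The bound for $\pp-\qq=\boldsymbol r_1-\kappa\nabla e$ follows.

In the weak version we use duality, with a cutoff at the inflow boundary as in \cite{DH}. Let $z\in H_0^1(\Omega)$ solve
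\[
-\epsilon\Delta z-\nabla\cdot(\bb z)+cz=e .
\]
The adjoint form of \eqref{energy}, with $\zeta=\psi+M$ and $M$ large, gives $\|z\|+\epsilon^{1/2}\|\nabla z\|\le C\|e\|$. Thus $\epsilon\Delta z=-\bb\cdot\nabla z+\phi$ with $\|\phi\|\le C\|e\|$.

Fix a smooth field $\boldsymbol m$ with $\boldsymbol m\cdot\nn\ge1$ on $\partial\Omega$. Use \eqref{rellich} with $\boldsymbol X=\epsilon\boldsymbol m+\chi\bb$ and multiply by $\epsilon$. Since
\[
2(-\bb\cdot\nabla z+\phi)\,\chi\,\bb\cdot\nabla z\le\tfrac12\chi\phi^2,
\]
we obtain
\[
\|\omega^{-1/2}\epsilon\,\partial_nz\|^2_{\partial\Omega}
=\epsilon\int_{\partial\Omega}(\epsilon+\chi\bb\cdot\nn)|\partial_nz|^2
\le C\big(\epsilon\|\nabla z\|^2+\|\phi\|^2\big)\le C\|e\|^2 .
\]
Green's formula and \eqref{erroreq} with $\rho=1$ now give
\[
\|e\|^2=(r_2,z)+\epsilon^{1/2}(\boldsymbol r_1,\nabla z)-\epsilon\langle\partial_nz,e\rangle\le CR(\pp,w)\|e\| .\qedhere
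\]
\end{proof}

\subsection{Uniform convergence on general domains}
In this subsection $f$ and $g$ are as in Theorem \ref{T3}, $g$ also denotes its extension, and constants may depend on both. By \eqref{rate} we only need good comparison functions. For small $\epsilon$ we construct one from the reduced equation, discarding the streamlines that come close to an edge or a point of tangency.

\begin{lemma}\label{reduced}
For $0<\sigma\le1$ there is $w_\sigma\in W^{1,\infty}(\Omega)$ with $w_\sigma=g$ on $\Gamma^-$ and
\begin{align*}
\|w_\sigma\|_{W^{1,\infty}(\Omega)}+\|\bb\cdot\nabla w_\sigma\|_{W^{1,\infty}(\Omega)}&\le C\sigma^{-2},\\
\|\bb\cdot\nabla w_\sigma+cw_\sigma-f\|&\le C\sigma^{1/4},\\
\|\omega^{1/2}(w_\sigma-g)\|_{\partial\Omega}&\le C\epsilon^{1/2}\sigma^{-1}.
\end{align*}
\end{lemma}

\begin{proof}
Extend $\bb$ to a bounded Lipschitz field on $\mathbb R^d$, and let $X(t,x)$ be its flow. For $x\in\Omega$ let $(t_-(x),t_+(x))\ni0$ be the maximal interval on which $X(t,x)\in\Omega$. Mollifying $\psi$ in \eqref{flow} shows that $\psi$ increases at rate at least $b_0$ along every trajectory in $\Omega$. Hence $|t_\pm|\le T$ for a constant $T$.

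Let $\Sigma$ be the union of the $(d-2)$-dimensional boundary simplices of $\T_0$. Define
\begin{gather*}
Z=\Sigma\cup\{x\in\partial\Omega\setminus\Sigma:|\bb\cdot\nn|\le\sigma\},\\
D(x)=\min_{t_-(x)\le t\le t_+(x)}\dist(X(t,x),Z),\qquad \phi=\min\{1,\max\{0,D/\sigma-1\}\}.
\end{gather*}
The set $Z$ is closed, and $\phi$ is constant along trajectories. The function $\tilde f=f-\bb\cdot\nabla g-cg$ is Lipschitz. Put
\[
\tilde u(x)=\int_{t_-(x)}^0\tilde f(X(t,x))\exp\Big(-\int_t^0c(X(t',x))\,dt'\Big)dt,\qquad w_\sigma=g+\phi\tilde u .
\]
Clearly $|\tilde u|\le C$.

\emph{Regularity.} If $D(x)>0$, both ends of the trajectory through $x$ lie inside boundary faces, at points with $|\bb\cdot\nn|>\sigma$. Nearby trajectories cross these faces transversally. So $t_\pm$, $D$ and $\tilde u$ are Lipschitz near $x$ with constant $C/\sigma$. If $D(x)=0$, then $\dist(X(t,x),Z)<\sigma$ for some $t\in(t_-(x),t_+(x))$. By continuity of the flow, $\phi=0$ near $x$. Therefore $\phi$ and $\phi\tilde u$ have $W^{1,\infty}$ norms at most $C\sigma^{-2}$. Differentiation along trajectories gives
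\begin{equation}\label{redres}
\bb\cdot\nabla w_\sigma+cw_\sigma-f=(\phi-1)\tilde f,
\end{equation}
and the first estimate follows.

\emph{Residual.} By \eqref{redres} it suffices to show $|\{D<2\sigma\}|\le C\sigma^{1/2}$. The flow is bi-Lipschitz, so for measurable $G\subset\mathbb R^d$,
\begin{equation}\label{occupation}
\int_\Omega\big|\{t:|t|\le T+1,\ X(t,x)\in G\}\big|\,dx\le C|G| .
\end{equation}
Suppose $|X(t_0,x)-z|<2\sigma$ with $|t_0|\le T$ and $z\in Z$. If $z\in\Sigma$, the trajectory spends time at least $\sigma$ in the $C\sigma$-neighborhood of $\Sigma$, whose volume is at most $C\sigma^2$. By \eqref{occupation}, such $x$ form a set of measure at most $C\sigma$.

If $z\notin\Sigma$, then $y(t)=(X(t,x)-z)\cdot\nn(z)$ satisfies $|y(t_0)|+|y'(t_0)|\le C\sigma$ and $|y''|\le C$. So the trajectory spends time at least $\sigma^{1/2}$ within distance $C\sigma$ of the hyperplane of a boundary face. Inside a fixed ball containing all the trajectories, these slabs have volume at most $C\sigma$. By \eqref{occupation}, such $x$ form a set of measure at most $C\sigma^{1/2}$.

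\emph{Boundary values.} We have $\phi=0$ within distance $\sigma$ of $Z$. At a boundary point outside $Z$ with $\bb\cdot\nn<0$, both $t_-$ and $\tilde u$ tend to zero. Hence $w_\sigma\ne g$ only at boundary points $x$ with $\bb\cdot\nn>\sigma$ and $\dist(x,Z)\ge\sigma$. For such $x$, the ball of radius $\sigma/C$ around $x$ meets $\partial\Omega$ in a flat disc that avoids $Z$. On this disc $\bb\cdot\nn>0$ by continuity. Thus $\chi(x)\ge\sigma/C$ and $\omega(x)\le C\epsilon\sigma^{-2}$, which gives the last estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We first describe a smoothing operator. Since $\Omega$ is Lipschitz, there are a finite smooth partition of unity $\{\varphi_i\}$ on $\overline\Omega$ and kernels $k_i\in C_c^\infty(\mathbb R^d)$ of integral one with the following property: $x+\delta y\in\Omega$ whenever $x\in\overline\Omega\cap\operatorname{supp}\varphi_i$, $y\in\operatorname{supp}k_i$ and $0<\delta\le1$. Put
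\[
M_iv(x)=\int v(x+\delta y)k_i(y)\,dy,\qquad Mv=\sum_i\varphi_iM_iv .
\]
Then $\|Mv\|_{H^2(\Omega)}\le C\delta^{-2}\|v\|$. By extension of $v$ to $\mathbb R^d$,
\begin{equation}\label{moll}
\|(M_i-1)v\|_{\Omega\cap\operatorname{supp}\varphi_i}\le C\delta^\vartheta\|v\|_{H^\vartheta(\Omega)},\qquad0\le\vartheta\le1 .
\end{equation}
As $Mw-w=\sum_i\varphi_i(M_i-1)w$, it follows that
\begin{equation}\label{mollgrad}
\|\nabla(Mw-w)\|\le C\delta^\vartheta\|w\|_{H^{1+\vartheta}(\Omega)},\qquad\vartheta\in\{0,\tfrac12\}.
\end{equation}
The multiplicative trace inequality then gives $\|Mw-w\|_{\partial\Omega}\le C\delta^{1/2}\|w\|_{H^1(\Omega)}$.

The residual $R(V)$ makes sense for $V=(\pp,w)\in H(\operatorname{div},\Omega)\times H^1(\Omega)$. For such $V$ let
\begin{gather*}
PV=\epsilon^{1/2}\nabla\cdot\pp+\bb\cdot\nabla w,\\
Q(V)=\|PV\|_{H^{1/2}(\Omega)}+\|\pp\|_{H^{1/2}(\Omega)}+\|w\|_{H^1(\Omega)} .
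\end{gather*}
We have
\begin{align*}
P(MV-V)=\sum_i\Big(&\varphi_i(M_i-1)PV+\varphi_i\big(\bb\cdot M_i\nabla w-M_i(\bb\cdot\nabla w)\big)\\
&+\nabla\varphi_i\cdot\big(\epsilon^{1/2}(M_i-1)\pp+\bb\,(M_i-1)w\big)\Big).
\end{align*}
The second term has norm at most $C\delta\|\nabla w\|$, because $\bb$ is Lipschitz. With \eqref{moll} we get $\|P(MV-V)\|+\|MV-V\|\le C\delta^{1/2}Q(V)$. For $0<s\le1$ take $\delta=s^{2/5}$ and the comparison pair $(MV,\nabla MV)$. This yields
\begin{equation}\label{Ksmooth}
\KK(s)\le R(V)+Cs^{1/5}Q(V)+\epsilon^{1/2}\|\nabla(Mw-w)\| .
\end{equation}

Suppose first that $\epsilon\le s^{1/6}$. Take $V=(0,w_\sigma)$ with $\sigma=s^{1/27}$. By Lemma \ref{reduced}, \eqref{Ksmooth} and \eqref{mollgrad} with $\vartheta=0$,
\[
\KK(s)\le C\big(\sigma^{1/4}+(\epsilon^{1/2}+s^{1/5})\sigma^{-2}\big)\le Cs^{1/108}.
\]

Suppose next that $\epsilon>s^{1/6}$. Take $V=(\qq,u)$, so that $R(V)=0$ and $PV=f-cu$. Applying \eqref{energy} to $u-g$, with $\zeta$ equal to a large constant minus $\psi$, gives $\|u\|_{H^1(\Omega)}\le C\epsilon^{-1/2}$. The equation then gives $\|\Delta u\|\le C\epsilon^{-3/2}$. On a Lipschitz domain, $\|v\|_{H^{3/2}(\Omega)}\le C\|\Delta v\|$ for $v\in H^1_0(\Omega)$ with $\Delta v\in L^2(\Omega)$ \cite{JK}. Hence $\|u\|_{H^{3/2}(\Omega)}\le C\epsilon^{-3/2}$ and $Q(V)\le C\epsilon^{-1}$. By \eqref{Ksmooth} and \eqref{mollgrad} with $\vartheta=\frac12$,
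\[
\KK(s)\le Cs^{1/5}\epsilon^{-1}\le Cs^{1/30}.
\]

Thus $\KK(s)\le Cs^{1/108}$ for all $\epsilon$. The theorem follows from \eqref{rate} and Theorem \ref{T2}.
\end{proof}

\subsection{The optimal rate for exponential layers}

\begin{proof}[Proof of Theorem \ref{T4}]
\emph{The weight.} Put $y_i=\epsilon+1-x_i$. Then $(\epsilon+d_+)/d\le\rho\le\epsilon+d_+\le y_i$ and $\partial_i\rho=-\rho^2/y_i^2$. Repeated differentiation gives $|D^j\rho|\le C\rho^{1-j}$ for $j\le3$, and hence $|D^j\kappa|\le C\rho^{1-j}$. The Cauchy--Schwarz inequality gives $\bb\cdot\nabla\rho\le-b/d$. So \eqref{rho} holds. We also have $|\{\rho\le\sigma\}|\le C\sigma$ for all $\sigma>0$.

\emph{The upper bound.} From \eqref{layer},
\begin{equation}\label{ub}
\rho^j|D^ju|\le C\ \ (0\le j\le3),\qquad \rho^{j-1}|D^ju|\le C(1+\epsilon\rho^{-2})\ \ (1\le j\le3).
\end{equation}
Fix a smooth function $\xi_0$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For $0<\sigma\le1$ let
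\[
\xi=\xi_0(\rho/\sigma),\qquad w=\xi u,\qquad W=(-\kappa\nabla w,w),\qquad Y=\rho\nabla W .
\]
Then $|D^j\xi|\le C\rho^{-j}$, and $\xi=1$ where $\rho\ge2\sigma$. The first component of $r(W)$ is zero, and the second is
\[
\rho\big((\xi-1)f+u\,\bb\cdot\nabla\xi-2\epsilon\nabla\xi\cdot\nabla u-\epsilon u\Delta\xi\big).
\]
It vanishes where $\rho\ge2\sigma$. It is bounded by \eqref{ub} and $\epsilon\le d\rho$, which with \eqref{cd} also give $|\rho f|\le C$. Hence $\alpha\le C\sigma^{1/2}$. By the product rule and \eqref{ub},
\begin{align*}
|\nabla Y|+|\nabla W|+|W|&\le C\Big(|w|+\sum_{j=1}^3\rho^{j-1}|D^jw|\Big)\\
&\le C\big(1+\epsilon\rho^{-2}\mathbf 1_{\{\rho\ge\sigma\}}+\sigma^{-1}\mathbf 1_{\{\rho\le2\sigma\}}\big).
\end{align*}
Let $\bar\sigma=\max\{\sigma,\epsilon/d\}$. Summation over dyadic level sets of $\rho$ bounds the $L^\tau$ norm of the middle term by $C\epsilon\bar\sigma^{1/\tau-2}\le C\sigma^{1/\tau-1}$. The other two terms obey the same final bound. Therefore
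\[
\KK(s)\le C\big(\sigma^{1/2}+s\,\sigma^{1/d-1/2}\big).
\]
For $s=N^{-1/d}$ and $\sigma=N^{-1/(d-1)}$, both terms equal $N^{-1/(2d-2)}$. Since $1/d\ge1/(2d-2)$, \eqref{sharp} follows from \eqref{rate} and Theorem \ref{T2}.

\emph{The lower bound.} Take $\bb=(1,\dots,1)$, $c=0$ and
\[
u(x)=\prod_{i=1}^d\Upsilon(x_i),\qquad \Upsilon(t)=t-\frac{e^{-(1-t)/\epsilon}-e^{-1/\epsilon}}{1-e^{-1/\epsilon}} .
\]
Then $g=0$ and $f=\sum_i\prod_{j\ne i}\Upsilon(x_j)$. The bounds $|\Upsilon^{(j)}(t)|\le C(1+\epsilon^{-j}e^{-(1-t)/\epsilon})$ and $\rho\le y_i$ give \eqref{layer}.

Let $u_L=u-x_1\cdots x_d$. Then $\|u_L\|\le C\epsilon^{1/2}$. For small $\epsilon$ we have $|u_L|\ge c_1>0$ on the strip $G=(1-\epsilon,1)\times(\frac14,\frac34)^{d-1}$. Consider a mesh with at most $N$ elements, and let $\Pi$ be the $L^2$ projection onto its piecewise polynomials of degree $\max\{k,d\}$. Then
\[
\|u-v\|\ge\|u-\Pi u\|=\|u_L-\Pi u_L\| .
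\]
For $A\ge1$, let $G'$ be the part of $G$ covered by elements with $h_K>A\epsilon$. These elements satisfy $|K\cap G|\le C|K|/A$. By the equivalence of norms on polynomials,
\[
\|\Pi u_L\|_{G'}\le CA^{-1/2}\|\Pi u_L\|\le CA^{-1/2}\epsilon^{1/2}.
\]
Fix $A$ so large that the right side is at most $\frac12c_1(|G|/2)^{1/2}$. Now take $\epsilon=\lambda N^{-1/(d-1)}$. The remaining elements have total volume at most $N(A\epsilon)^d=A^d\lambda^{d-1}\epsilon$, which is at most $|G|/2$ for a small fixed $\lambda$. Then $|G'|\ge|G|/2$, and
\[
\|u_L-\Pi u_L\|_{G'}\ge\tfrac12c_1(|G|/2)^{1/2}=c_0N^{-1/(2d-2)}.\qedhere
\]
\end{proof}

\section{Extension to transport reaction problems}
Finally we consider
\begin{equation}\label{transport}
\bb\cdot\nabla u+cu=f\ \text{ in }\Omega,\qquad u=g\ \text{ on }\Gamma^-,
\end{equation}
under \eqref{flow}, with $f\in H^1(\Omega)$ and $g\in L^2(\partial\Omega)$. The solution may be discontinuous. We apply the method of Section 2 with
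\begin{gather*}
\rho=1,\qquad\U=H^1(\Omega),\qquad\LL v=\bb\cdot\nabla v+cv,\\
\ff=f,\qquad B_\partial=\max\{-\bb\cdot\nn,0\}^{1/2},\qquad\gb=B_\partial g .
\end{gather*}
For $v\in H^1(\Omega)$ and $\zeta=\max\psi-\psi$, integration by parts gives
\[
(\LL v,\zeta v)\ge\tfrac{b_0}2\|v\|^2-\tfrac12\|\zeta^{1/2}B_\partial v\|_{\partial\Omega}^2 .
\]
Therefore
\begin{equation}\label{graph}
\|v\|+\|\bb\cdot\nabla v\|\le C\big(\|\LL v\|+\|B_\partial v\|_{\partial\Omega}\big).
\end{equation}
By Lemma \ref{reduced} and the density of smooth data in $L^2(\Omega)\times L^2(\partial\Omega)$, there are $w_n\in H^1(\Omega)$ with $R(w_n)\to0$. By \eqref{graph}, all such sequences converge in the graph norm to the same function $u$, the strong solution of \eqref{transport}.

\begin{theorem}
The adaptive approximations $u_\ell$ of \eqref{transport} satisfy
\[
\|u-u_\ell\|+\|\bb\cdot\nabla(u-u_\ell)\|\le CE(\T_\ell).
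\]
For every $\T_*\in\mathbb T$ with $C_1\#\T_*\le N_\ell$ and every $v\in\U_{\T_*}$,
\begin{align*}
E(\T_\ell)\le C\big(&\|u-v\|+\|\bb\cdot\nabla(u-v)\|+\|B_\partial(g-v)\|_{\partial\Omega}\\
&+S_{\T_*}(v)+\osc(\T_*)\big).
\end{align*}
If \eqref{transport} has a solution $u\in W^{2,\tau}(\Omega)$, then
\[
E(\T_\ell)\le CN_\ell^{-1/d}\big(\|u\|_{W^{2,\tau}(\Omega)}+\|\nabla f\|\big).
\]
The constants are independent of $f$ and $g$.
\end{theorem}

\begin{proof}
Apply \eqref{graph} to $u_\ell-w_n$ and let $n\to\infty$ to get the first estimate. The second follows from Theorem \ref{T1}, the inequality $E(\T_*)^2\le J_{\T_*}(v)$, \eqref{l3} and $\LL u=f$. For the third, use \eqref{rate} with the comparison pair $(u,\nabla u)$, for which $\alpha=0$.
\end{proof}

\begin{remark}
For linear elements on quasi-uniform meshes, the rate $N^{-1/d}$ in the graph norm is proved in \cite{CFLQ} for $u\in H^2(\Omega)$. In the plane, the adaptive method attains it for $u\in W^{2,1}(\Omega)$ and $f\in H^1(\Omega)$. The same proof applies to any system \eqref{system} that has a strong solution and an estimate of the form \eqref{graph}.
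\end{remark}

\end{document}
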